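# The loop-space exponent of SU(n)

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $p$ be an odd prime and $t\ge 2n$. We prove that the identity map of $\Omega^t\mathrm{SU}(n)_{(p)}$ has order exactly the $p$-part of $p^{n-1}(n-1)!$, and we obtain the corresponding result for the symplectic and spin groups. This extends the Cohen–Moore–Neisendorfer exponent theorem from spheres to the classical groups. At every prime we bound the homotopy exponent of $\mathrm{SU}(n)$ linearly in $n$; the previous bounds were quadratic. We also prove Davis's exponent conjecture on the $E_2$-term of the unstable Adams–Novikov spectral sequence, and show that the Davis–Sun lower bound is sharp there up to a logarithmic term.

## 1. Introduction

Fix a prime $p$, with valuation $\nu$. The *homotopy exponent* $\exp_p(X)$ is the largest $e$ such that some homotopy group of $X$ has an element of order $p^e$.

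A stronger way to bound torsion is to bound the order of the identity map of an iterated loop space $\Omega^tX_{(p)}$. This is the least $p^e$ for which the $p^e$-th power map is null-homotopic. Equivalently, it is the least $p^e$ that kills $[\Sigma^tZ,X_{(p)}]$ for every pointed CW complex $Z$.

For $X=S^{2n+1}$ and $p$ odd, both problems have the answer $e=n$ when $t$ is large. This is the theorem of Cohen, Moore and Neisendorfer [CMN], together with work of Selick [Se], Neisendorfer [N] and Gray [G]. We consider both problems for $\mathrm{SU}(n)$, $n\ge2$.

Let $S(k,m)$ denote the Stirling numbers of the second kind, and put
$$s_p(n)=n-1+\nu(\lfloor n/p\rfloor!),\qquad N_p(n)=n-1+\nu((n-1)!),$$
$$e_p(n,k)=\min_{m\ge n}\nu\big(m!\,S(k,m)\big),\qquad \bar e_p(n)=\max_{k\ge n}e_p(n,k).$$

### Previous results

**Lower bounds.** For odd $p$, Davis [D1] showed that the $v_1$-periodic group $v_1^{-1}\pi_{2k}\mathrm{SU}(n)$ is cyclic of order $p^{e_p(n,k)}$. It follows that $\exp_p\mathrm{SU}(n)\ge\bar e_p(n)$, and he conjectured that equality holds [D2, DS]. Davis and Sun [DS] proved, for every $p$, that both $\bar e_p(n)$ and $\exp_p\mathrm{SU}(n)$ are at least $s_p(n)$.

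**Upper bounds.** The best general bounds I know are those of Davis and Theriault [DT]. For odd $p$ they proved $\exp_p\mathrm{SU}(n)\le N_p(n)$ when $n<p^2+p$. For larger $n$ they proved the quadratic bound
$$\exp_p\mathrm{SU}(n)\le n+p-3+\binom{\lfloor (n-2)/(p-1)\rfloor-p+2}{2}.$$

**The periodic part.** Let $\Phi$ be Bousfield's $v_1$-stabilization functor from spaces to spectra. Fisher [Fi], proving a conjecture of Bousfield, showed for odd $p$ that the identity of $\Phi\mathrm{SU}(n)$ has order $p^{N_p(n)}$. Hence the identity of every iterated loop space of $\mathrm{SU}(n)_{(p)}$ has at least this order, and $\bar e_p(n)\le N_p(n)$. Davis [D3] determined $\bar e_2(n)$ for $n=2^a$ and $2^a+1$.

### New results

**Theorem A.** *Let $p$ be odd and $n\ge2$. For every $t\ge2n$, the identity map of $\Omega^t\mathrm{SU}(n)_{(p)}$ has order exactly $p^{N_p(n)}$. Consequently*
$$\exp_p\mathrm{SU}(n)\le n-1+\nu((n-1)!).$$
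*If $n=2m$, both statements also hold with $\mathrm{SU}(n)$ replaced by $\mathrm{Sp}(m)$, $\mathrm{Spin}(2m+1)$ or $\mathrm{Spin}(2m+2)$.*

In each case $n$ is the Coxeter number. The theorem says that the loop-space exponent of $\mathrm{SU}(n)$ equals that of its $v_1$-periodic part, which is the loop-space analogue of Davis's conjecture.

The upper and lower bounds for $\exp_p\mathrm{SU}(n)$ now differ by less than $n/p$. For example, the known range $114\le\exp_3\mathrm{SU}(100)\le1228$ becomes $114\le\exp_3\mathrm{SU}(100)\le147$.

The method also gives a linear bound at the prime 2.

**Theorem B.** $\exp_2\mathrm{SU}(n)\le4(n-1)$.

Next let $E_2^{s,t}(\mathrm{SU}(n))\Rightarrow\pi_{t-s}\mathrm{SU}(n)_{(p)}$ be the unstable Adams–Novikov spectral sequence based on $BP$ [BCM]. Its $E_2$-term vanishes for even $t$. For $k\ge n$, the group $E_2^{1,2k+1}$ is cyclic of order $p^{e_p(n,k)}$ [Be, D1, BD]. We show that this line bounds all the others.

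**Theorem C.** *For every prime $p$, all $k\ge n$ and all $s\ge0$,*
$$p^{e_p(n,k)}\,E_2^{s,2k+1}(\mathrm{SU}(n))=0.$$
*Thus the largest order of an element of $E_2^{s,t}$ with $t\ge 2n$ is exactly $p^{\bar e_p(n)}$.*

Finally, we prove the near-sharpness that Davis and Sun observed numerically.

**Theorem D.** *For every prime $p$ and $n\ge 2$,*
$$s_p(n)\le\bar e_p(n)\le s_p(n)+\log_pn+2.$$

Davis's conjecture on the homotopy groups themselves is not settled here. By Theorem C it can fail only through extensions between different Adams–Novikov filtrations. By Theorem D, $N_p(n)-\bar e_p(n)=n/p+O(\log n)$. So for large $n$ the conjecture cannot be proved, as it was for spheres, by showing that a power map is null.

### Method

The argument of [DT] climbs the tower $\mathrm{SU}(2)\subset\mathrm{SU}(3)\subset\cdots$ using maps $S^{2i+1}\to\mathrm{SU}(i+1)$ of degree $i!$. It loses a factorial at each step.

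We use the same maps together with an unstable Adams operation, which has a different eigenvalue on each sphere of the tower. Such operations were used by Sullivan and Wilkerson [Su, Wi] to split spaces according to eigenvalues that are distinct modulo $p$. Here Lagrange interpolation separates all the eigenvalues, at the cost of a controlled denominator. The total loss is then a maximum over the spheres rather than a sum, and at odd primes this maximum equals Fisher's lower bound.

### Notation

Put $d=n-1$. For odd $p$, let $r>1$ be a primitive root modulo $p^2$. For $p=2$, let $r=5$. Define
$$c(j)=\sum_{u=1}^{j}\nu(r^u-1).$$
For odd $p$, the valuation $\nu(r^u-1)$ is $1+\nu(u)$ if $p-1$ divides $u$, and is $0$ otherwise. For $p=2$ it is $2+\nu(u)$. Therefore
$$c(j)=\sum_{a\ge0}\Big\lfloor\frac{j}{(p-1)p^a}\Big\rfloor\le\frac{pj}{(p-1)^2}\le j\quad(p\text{ odd}),\qquad c(j)\le3j\quad(p=2).\tag{1}$$

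## 2. An algebraic lemma

**Lemma 1.** *Let $0=M_0\to M_1\to\cdots\to M_d$ be maps of modules over the polynomial ring $\mathbb Z_{(p)}[\psi]$. For $1\le i\le d$, suppose given a module $Q_i$ and module maps $q_i:M_i\to Q_i$ and $b_i:Q_i\to M_i$ such that:*

1. *the sequence $M_{i-1}\to M_i\to Q_i$ is exact at $M_i$;*
2. *$\psi$ acts on $Q_i$ as an integer $\lambda_i$, and the $\lambda_i$ are distinct;*
3. *$p^{\epsilon_i}Q_i=0$;*
4. *$q_ib_i$ is multiplication by a nonzero integer $\beta_i$.*

*Put $L_i(T)=\prod_{j<i}(T-\lambda_j)$ and $R_i(T)=\prod_{j>i}(T-\lambda_j)$. Then $p^eM_d=0$, provided that for every $i$*
$$e\ \ge\ \nu(\beta_i)+\nu(R_i(\lambda_i))+\max\{\epsilon_i,\ \nu(L_i(\lambda_i))\}.\tag{2}$$

*Proof.* By (2), the numbers
$$a_i=\frac{p^e}{\beta_i\,L_i(\lambda_i)\,R_i(\lambda_i)}$$
lie in $\mathbb Z_{(p)}$. Lagrange interpolation of the constant polynomial $p^e$ gives the identity
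$$p^e=\sum_{i=1}^d a_i\beta_i\,L_i(T)R_i(T)\quad\text{in }\mathbb Z_{(p)}[T].$$
Fix $x\in M_d$ and an index $i$. It suffices to show that $a_i\beta_iL_i(\psi)R_i(\psi)x=0$.

By hypotheses 1 and 2, the operator $\psi-\lambda_j$ sends $M_j$ into the image of $M_{j-1}$. Applying this repeatedly shows two things:

- $R_i(\psi)x$ is the image of some $y\in M_i$;
- $L_i(\psi)$ kills $M_{i-1}$.

By hypothesis 4, the element $\beta_iy-b_iq_iy$ lies in the kernel of $q_i$. It therefore comes from $M_{i-1}$ and is killed by $L_i(\psi)$. Since $b_i$ commutes with $\psi$, we get
$$\beta_iL_i(\psi)y=L_i(\psi)\,b_iq_iy=L_i(\lambda_i)\,b_iq_iy.$$
Multiplying by $a_i$ gives
$$a_i\beta_iL_i(\psi)y=b_i\Big(\frac{p^e}{\beta_iR_i(\lambda_i)}\,q_iy\Big).$$
By (2), the coefficient on the right is divisible by $p^{\epsilon_i}$, so the right side is zero. The image of the left side in $M_d$ is $a_i\beta_iL_i(\psi)R_i(\psi)x$. ∎

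We will always take $\lambda_i=r^{i+1}$. Since $r$ is prime to $p$, condition (2) then reads
$$e\ge\nu(\beta_i)+c(d-i)+\max\{\epsilon_i,\ c(i-1)\}.\tag{3}$$

## 3. Adams operations on the unitary tower

Let $X_i$ and $Y_i$ be the $p$-completions of $\mathrm{SU}(i+1)$ and $S^{2i+1}$. Thus $X_0$ is a point, and for $i\ge1$ there are fibre sequences
$$X_{i-1}\longrightarrow X_i\xrightarrow{\ q_i\ }Y_i.\tag{4}$$

We use the following results of Bott [Bo1, Bo2]:

- $\pi_j\mathrm{SU}(n)$ is torsion-free for $j<2n$.
- $\pi_{2i+1}\mathrm{SU}(i+1)\cong\mathbb Z$, and its image in $\pi_{2i+1}S^{2i+1}$ has index $i!$.

**Lemma 2.** *There are pointed self-maps $\psi$ of all the spaces $X_i$ and $Y_i$ with the following properties.*

1. *They commute up to pointed homotopy with the maps in (4).*
2. *On $Y_i$, the map $\psi$ has degree $r^{i+1}$.*
3. *Every pointed map $b:Y_i\to X_i$ satisfies $\psi b\simeq b\psi$.*

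*Proof.* We use Sullivan's Galois symmetry [Su], which rests on the Artin–Mazur comparison theorem [AM]. Let $V$ be a smooth variety over $\mathbb Q$ with a rational base point and with $V(\mathbb C)$ simply connected. Then $\mathrm{Gal}(\overline{\mathbb Q}/\mathbb Q)$ acts on the $p$-completion of $V(\mathbb C)$ in the pointed homotopy category. The action is natural for pointed morphisms over $\mathbb Q$, and it induces the usual Galois action on $p$-adic étale cohomology.

Apply this to the morphisms
$$\mathrm{SL}_i\longrightarrow\mathrm{SL}_{i+1}\longrightarrow\mathbb A^{i+1}\setminus\{0\},$$
given by $g\mapsto\mathrm{diag}(g,1)$ and by taking the last column. On complex points they are equivalent to $\mathrm{SU}(i)\to\mathrm{SU}(i+1)\to S^{2i+1}$.

The degree $2i+1$ cohomology of $\mathbb A^{i+1}\setminus\{0\}$ is the Galois module $\mathbb Z_p(-i-1)$. The cyclotomic character is surjective onto $\mathbb Z_p^\times$, so some Galois element acts on $\mathbb Z_p(-1)$ by $r$. Let $\psi$ be the action of this element. Properties 1 and 2 follow.

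For property 3, note that $[Y_i,X_i]=\pi_{2i+1}X_i\cong\mathbb Z_p$, and that $q_i$ maps this group injectively to $\pi_{2i+1}Y_i$. The maps $q_i\psi b\simeq\psi q_ib$ and $q_ib\psi$ have the same degree. Hence $\psi b\simeq b\psi$. ∎

Fix $t\ge2n$ and a pointed CW complex $Z$. For $i\le d$, set
$$M_i=[\Sigma^tZ,X_i],\qquad Q_i=[\Sigma^tZ,Y_i].\tag{5}$$
These are $\mathbb Z_{(p)}$-modules, and postcomposition with any pointed map is a homomorphism. So they are $\mathbb Z_{(p)}[\psi]$-modules. By Lemma 2, the maps in (4) and all maps $Y_i\to X_i$ induce module maps. Hypothesis 1 of Lemma 1 holds because (4) is a fibre sequence.

For $i\le d$, the homotopy groups of $\mathrm{SU}(i+1)$ and $S^{2i+1}$ are finite in degrees at least $2n$. The groups (5) are therefore unchanged if completion is replaced by localization at $p$.

## 4. Proofs of Theorems A and B

### The upper bound in Theorem A

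Let $p$ be odd. Then $Y_i$ is an H-space, so a self-map of positive integer degree $a$ is homotopic to the $a$-th power map. It therefore induces multiplication by $a$ on $Q_i$. In particular, $\psi$ acts on $Q_i$ as $\lambda_i=r^{i+1}$.

Choose $b_i:Y_i\to X_i$ such that $q_ib_i$ has degree $i!$. Then hypothesis 4 holds with $\beta_i=i!$.

By [CMN, N, Se], the $p^i$-th power map on $\Omega^{2i}(S^{2i+1}\langle2i+1\rangle)_{(p)}$ is null-homotopic, where $\langle 2i+1\rangle$ denotes the $(2i+1)$-connected cover. Since $t\ge2i+2$, it follows that $p^iQ_i=0$. We may thus take $\epsilon_i=i$.

By (1), the right side of (3) is at most
$$\nu(i!)+(d-i)+i\ \le\ d+\nu(d!)=N_p(n).$$
By Lemma 1, $p^{N_p(n)}$ kills $[\Sigma^tZ,\mathrm{SU}(n)_{(p)}]$ for every $Z$.

Taking $Z$ to be a CW model of $\Omega^t\mathrm{SU}(n)_{(p)}$ bounds the order of the identity. Taking $Z=S^0$ bounds the $p$-torsion of $\pi_t\mathrm{SU}(n)$ for all $t\ge2n$. The lower homotopy groups are torsion-free, so $\exp_p\mathrm{SU}(n)\le N_p(n)$.

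### The lower bound in Theorem A

This is Fisher's result [Fi]. We recall why it holds. If the $p^e$-th power map on $\Omega^t\mathrm{SU}(n)_{(p)}$ is null, then $p^e$ kills the identity of $\Phi\mathrm{SU}(n)$, and hence kills its $p$-adic $K$-theory.

By Bousfield [Bou], this $K$-theory is, up to a shift in degree, the cokernel of the Adams operation $\psi^p$ on
$$\widetilde K^0(\mathbb{CP}^{d};\mathbb Z_p)=x\mathbb Z_p[x]/(x^{d+1}).$$
Rationally, the preimage of $x$ under $\psi^p$ is $(1+x)^{1/p}-1$. Its top coefficient $\binom{1/p}{d}$ has valuation $-d-\nu(d!)$. Hence $e\ge N_p(n)$.

### The other classical groups

Let $n=2m$ and localize at the odd prime $p$. Let $\sigma(g)=J\bar gJ^{-1}$ be the involution of $\mathrm{SU}(2m)$ with fixed group $\mathrm{Sp}(m)$. Let $\pi$ be the projection to $\mathrm{SU}(2m)/\mathrm{Sp}(m)$, and define a map $\xi$ in the opposite direction by $\xi(\pi g)=g\sigma(g)^{-1}$.

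Harris [H] showed that $\pi\xi$ is a $p$-local equivalence. Consequently $\mathrm{Sp}(m)$ is a retract of $\mathrm{SU}(2m)$, and it inherits both upper bounds.

For the lower bound, choose $Z$ so that $M=[\Sigma^tZ,\mathrm{SU}(2m)]$ has an element of order $p^{N_p(2m)}$. For $x\in M$, write
$$2x=(x+\sigma x)+(x-\sigma x).$$

We have $\xi_*\pi_*=1-\sigma$, and $\xi_*$ is injective. Thus $\pi_*(x+\sigma x)=0$, and the first summand comes from $\mathrm{Sp}(m)$.

The map $\sigma$ is homotopic to complex conjugation, which covers a self-map of $S^{4m-1}$ of degree 1. So the second summand comes from $\mathrm{SU}(2m-1)$. By the upper bound already proved, it is killed by $p^{N_p(2m)-1}$.

It follows that $[\Sigma^tZ,\mathrm{Sp}(m)]$ has an element of order $p^{N_p(2m)}$.

Finally, there are $p$-local equivalences [H, Fr]
$$\mathrm{Spin}(2m+1)\simeq\mathrm{Sp}(m),\qquad\mathrm{Spin}(2m+2)\simeq\mathrm{Spin}(2m+1)\times S^{2m+1}.$$
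Both exponents of the sphere factor are $m\le N_p(2m)$. This completes the proof of Theorem A. ∎

### Proof of Theorem B

Take $p=2$ and $Z=S^0$ in (5). By James [J], $4^i$ kills the 2-torsion of $\pi_*S^{2i+1}$, so we may take $\epsilon_i=2i$.

On an odd-dimensional sphere, Hilton's formula [Wh, Ch. XI, §8] reads
$$(a\iota)\circ\alpha=a\alpha+\binom a2\,[\iota,\iota]\circ h_0(\alpha),$$
where $h_0$ is the Hopf–Hilton invariant, and the class $[\iota,\iota]\circ h_0(\alpha)$ is killed by 2. Thus a map of degree $a\equiv0$ or $1\pmod4$ induces multiplication by $a$ on homotopy groups.

In particular, $\psi$ acts on $Q_i$ as $5^{i+1}$. Choose $b_i$ such that $q_ib_i$ has degree $\beta_i=\mathrm{lcm}(4,i!)$. Then all the hypotheses of Lemma 1 hold.

We have $\nu(\beta_i)\le i+1$ and $\max\{2i,c(i-1)\}\le3i-1$. So the right side of (3) is at most
$$(i+1)+3(d-i)+(3i-1)=3d+i\le4d.$$
Hence $2^{4d}$ kills the 2-torsion of $\pi_t\mathrm{SU}(n)$ for $t\ge2n$. There is no torsion in lower degrees. ∎

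## 5. Proof of Theorem C

In the stable setting, Adams operations on $BP$-comodules go back to Novikov. For torsion bounds on the stable $E_2$-term and for the action of these operations on Ext, see Burklund [Bu] and Ma–Xu [MX]. The point in the unstable setting is that $\Psi^j$ is integral for every positive integer $j$, including multiples of $p$.

### The description of the $E_2$-term

We recall the following from [BCM] and [Be]. Let $A=BP_*$ and $\Gamma=BP_*BP=A[h_1,h_2,\dots]$, where $h_i$ is the conjugate of the usual generator $t_i$.

Let $M$ be a free $A$-module on generators of positive odd degree. Define $U(M)\subset\Gamma\otimes_AM$ to be the $A$-span of the elements
$$h_1^{i_1}h_2^{i_2}\cdots\otimes y,\qquad y\in M\text{ homogeneous},\quad2(i_1+i_2+\cdots)<\deg y.\tag{6}$$
This is again a free module on generators of positive odd degree, and $U$ is a subcomonad of $\Gamma\otimes_A-$. An *unstable comodule* is such a module $M$ with a $\Gamma$-coaction landing in $U(M)$.

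An unstable comodule $M$ has a cobar resolution
$$0\to M\to U(M)\to U^2(M)\to\cdots.\tag{7}$$
This is a complex of unstable comodules, and it is split exact over $A$. Call an element $w$ of a comodule *invariant* if its coaction is $1\otimes w$. Then $\mathrm{Ext}^{s,t}_{\mathcal U}(M)$ is the $s$-th cohomology of the complex of degree $t$ invariants in $U^{\bullet+1}(M)$.

Finally,
$$E_2^{s,t}(\mathrm{SU}(n))=\mathrm{Ext}_{\mathcal U}^{s,t}(B_n),$$
where $B_n$ is the module of coalgebra primitives in $BP_*\mathrm{SU}(n)$. It is free on generators of degrees $3,5,\dots,2n-1$.

### The operations

The left and right units identify $\Gamma_{\mathbb Q}$ with $A_{\mathbb Q}\otimes_{\mathbb Q}A_{\mathbb Q}$. Hence every comodule $M$ satisfies $M_{\mathbb Q}=A_{\mathbb Q}\otimes_{\mathbb Q}W$, where $W$ is the graded vector space of invariants of $M_{\mathbb Q}$.

For an unstable comodule $M$ and an integer $j\ge1$, let $\Psi^j$ be the $A_{\mathbb Q}$-linear endomorphism of $M_{\mathbb Q}$ that multiplies $W_{2k+1}$ by $j^k$. It is a comodule map, natural in $M$.

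**Lemma 3.** $\Psi^j(M)\subset M$.

*Proof.* Let $\rho:\Gamma_{\mathbb Q}\to A_{\mathbb Q}$ be the ring map with
$$\rho(\eta_La)=a,\qquad\rho(\eta_Ra)=j^{\deg(a)/2}a.$$
The formula
$$\theta(\gamma\otimes y)=j^{(\deg y-1)/2}\rho(\gamma)\,y$$
gives a well-defined $A$-linear map $\Gamma\otimes_AM_{\mathbb Q}\to M_{\mathbb Q}$. The composite of the coaction with $\theta$ is $\Psi^j$, because both maps are $A_{\mathbb Q}$-linear and they agree on $W$.

It therefore suffices to show that $\theta$ sends each element (6) into $M$. For such an element, $(\deg y-1)/2\ge i_1+i_2+\cdots$. So it is enough to prove that
$$w_a:=j\rho(h_a)\in A\quad\text{for all }a\ge0,$$
where $h_0=1$.

Let $\log x=\sum\ell_ax^{p^a}$ be the logarithm of the formal group law $F$ of $BP$. Conjugating the standard formula for $\eta_R(\ell_a)$ gives
$$\ell_a=\sum_{i=0}^a\eta_R(\ell_i)\,h_{a-i}^{p^i}.$$
Apply $\rho$ and multiply by $j$. Since $\deg\ell_i=2(p^i-1)$, we obtain
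$$j\ell_a=\sum_{i=0}^a\ell_i\,w_{a-i}^{p^i}.$$
This says that $j\log x=\sum_a\log(w_ax^{p^a})$, or equivalently
$$[j]_F(x)=\sum_{a\ge0}{}^{F}\ w_ax^{p^a}.$$
The left side has coefficients in $A$. On the right, the coefficient of $x^{p^a}$ is $w_a$ plus a polynomial over $A$ in $w_0,\dots,w_{a-1}$. By induction, $w_a\in A$. ∎

### Completion of the proof

Fix $m\ge n$, and define
$$D=\sum_{j=1}^m(-1)^{m-j}\binom mj\Psi^j.$$
By Lemma 3 this is a natural endomorphism of unstable comodules. On invariants of degree $2k+1$, with $k\ge1$, it is multiplication by
$$\sum_{j=1}^m(-1)^{m-j}\binom mjj^k=m!\,S(k,m).\tag{8}$$

The invariants of $(B_n)_{\mathbb Q}$ lie in degrees $2i+1$ with $1\le i\le n-1$. For these $i$ we have $S(i,m)=0$. Since $B_n$ is torsion-free, $D=0$ on $B_n$.

By naturality, $D$ is a chain endomorphism of the resolution (7) of $B_n$, and it extends the zero map of $B_n$. Comodule maps into $U(M')$ are the same as $A$-linear maps into $M'$, and (7) is split exact over $A$. The usual comparison argument for relatively injective resolutions therefore shows that $D$ is null-homotopic through comodule maps.

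Thus $D$ induces zero on $\mathrm{Ext}^{s,2k+1}_{\mathcal U}(B_n)$. By (8), this group is killed by $m!\,S(k,m)$. It is a $\mathbb Z_{(p)}$-module and $m\ge n$ was arbitrary, so it is killed by $p^{e_p(n,k)}$. The last assertion of Theorem C follows from the known 1-line. ∎

## 6. Proof of Theorem D

The lower bound is [DS, Theorem 1.4(ii)]. For the upper bound, put
$$f=\nu(\lfloor d/p\rfloor!),\qquad\delta=\max_{1\le u<d}\nu(r^u-1),$$
with $\delta=0$ if $d=1$. Then $d+f\le s_p(n)$ and $\delta\le2+\log_pn$. We prove the more precise inequality
$$\bar e_p(n)\le d+f+\delta.\tag{9}$$

We need a standard estimate for binomial polynomials, familiar from Amice's work on $p$-adic interpolation.

**Lemma 4.** *If $H\in\mathbb Q[x]$ has degree at most $d$ and $H(\mathbb Z)\subset\mathbb Z$, then $p^fH(px)\in\mathbb Z_{(p)}[x]$.*

*Proof.* It suffices to treat $H=\binom xm$ with $m\le d$. In the product
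$$m!\binom{px}m=\prod_{u=0}^{m-1}(px-u),$$
at least $\lfloor m/p\rfloor$ factors are divisible by $p$ in $\mathbb Z[x]$. Also $\nu(m!)-\lfloor m/p\rfloor=\nu(\lfloor m/p\rfloor!)\le f$. ∎

Fix $k\ge n$ and let $e=e_p(n,k)$. Truncate the expansion $x^k=\sum_m m!\,S(k,m)\binom xm$ to define
$$P(x)=\sum_{m=1}^dm!\,S(k,m)\binom xm=\sum_{i=1}^da_ix^i.$$
Then $P(1)=1$, and $P(x)\equiv x^k\pmod{p^e}$ for every integer $x$.

Apply Lemma 4 to $H(x)=p^{-e}\big(P(rx)-r^kP(x)\big)$. Comparing coefficients gives
$$\nu(a_i)+i+\nu(r^i-r^k)\ge e-f\qquad(1\le i\le d).$$
By the definition of $\delta$, at most one index $i\in\{1,\dots,d\}$ satisfies $\nu(r^i-r^k)>\delta$. So for all $i$, with at most one exception,
$$\nu(a_i)+i\ge e-f-\delta.\tag{10}$$

To remove the exception, use
$$\sum_{i=1}^da_i(p^i-p^k)=P(p)-p^kP(1)\equiv0\pmod{p^e}.$$
Since $k>d$, the $i$-th term has valuation exactly $\nu(a_i)+i$. The sum, and all its terms but at most one, have valuation at least $e-f-\delta$. Hence so does the remaining term, and (10) holds for every $i$.

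It follows that $\nu(a_i)\ge e-f-\delta-d$ for all $i$. But $\sum a_i=P(1)=1$, so $e\le d+f+\delta$. This proves (9) and Theorem D. ∎

Inequality (9) can be an equality. For $p=3$ and $n=24,25,26,27$, its right side is $28,29,30,31$. These are the values of $\bar e_3(n)$ in [DS, Table 1].
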